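\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\newcommand\M{\mathcal{M}}
\newcommand\HH{\mathcal{H}}
\newcommand\W{\mathcal{W}}
\newcommand\NN{\mathcal{N}}
\newcommand\R{\mathbb{R}}
\newcommand\Cx{\mathbb{C}}
\newcommand\E{\mathbb{E}}
\newcommand\PP{\mathbb{P}}
\newcommand\CC{\mathcal{C}}
\newcommand\dd{\,\mathrm{d}}
\newcommand\one{\mathbf{1}}
\newcommand\eps{\varepsilon}
\newcommand\Bh{\widehat{B}}
\newcommand\Bc{B_{\mathbb{C}}}
\newcommand\oPi{\overline{\Pi}}
\newcommand\onu{\overline{\nu}}
\DeclareMathOperator\dist{dist}
\DeclareMathOperator\inj{inj}
\DeclareMathOperator\tr{tr}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title{Almost sure universality for\\ Riemannian random waves}
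\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study linear combinations of Laplace eigenfunctions with i.i.d.\ centered coefficients of unit variance, on a smooth compact manifold $\M$ of dimension $d\geq2$. Fix $\eta_0>\pi/\inj(\M)$. For all spectral windows of width at least $\eta_0$, we prove that the nodal measure is asymptotic, in every $L^q$, to the mean nodal measure of the Gaussian model. If the coefficients have a moment of order $2d/(d-1)$, this convergence and a functional Salem--Zygmund theorem hold almost surely, for all these windows at once. For windows of width $\lambda^\tau$ at frequency $\lambda$, a moment of order $2d/(d-1+\tau)$ is enough. Neither the threshold on the width nor these exponents can be lowered in general. The main tool is a deterministic bound $e^{o(\lambda)}$, in a local form, for the nodal volume of a sum of eigenfunctions of a smooth metric. For analytic metrics we also obtain exponential concentration.
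\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction and main results}

\subsection{Introduction}

Salem and Zygmund \cite{SZ} showed that the values of almost every trigonometric polynomial with random signs are asymptotically Gaussian. Angst and Poly \cite{AP} turned this into a method for counting zeros, and Gass \cite{Ga} carried the method over to compact Riemannian manifolds. For Gaussian combinations of the eigenfunctions with frequency in $[0,\lambda]$ or in $]\lambda-\lambda^\tau,\lambda]$, $\tau>0$, he proved that almost surely the wave seen from a uniform point converges in law to a Euclidean random wave, and that its nodal set equidistributes. The latter question goes back to Zelditch \cite{Ze}. Two natural cases lie outside \cite{Ga}: monochromatic windows, whose width stays bounded, and non-Gaussian coefficients. This article treats both together.

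For Gaussian monochromatic waves, Canzani and Hanin \cite{CH20} bounded the variance of the nodal volume under assumptions on the geodesic flow. Stecconi and Todino \cite{ST} recently obtained the bound $O(\lambda^{1-d}/\log\lambda)$ for the normalized variance on manifolds without conjugate points, and the exact order for large bands. Such bounds give almost sure convergence along the sequences of windows on which they are summable. For non-Gaussian coefficients, the closest result is due to Kabluchko, Sartori and Wigman \cite{KSW,SW}. It gives the asymptotics of the \emph{expected} nodal volume on \emph{real analytic} manifolds. On a general analytic surface it requires windows of width at least $\lambda/\log\lambda$.

Analyticity serves there to bound the nodal volume in the regions where the wave is very small. When the coefficients have atoms, the Kac--Rice formula is unavailable and some deterministic bound is needed. For smooth metrics the available bounds are weak. Logunov's polynomial estimate \cite{Lo} concerns a single eigenfunction, and even in that case a failure of Yau's linear bound has been announced \cite{OA}. For sums of eigenfunctions, the best general estimate that we know is the bound $e^{C\lambda^2}$ which follows from the work of Naber and Valtorta on singular sets \cite{NV}; see \cite{ShZ} for recent progress in the case of harmonic functions.

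We replace this bound by $e^{o(\lambda)}$. Locally, the nodal volume is subexponential in the doubling index. On the other hand, the doubling index of a random wave at the scale of the wavelength turns out to have an exponential tail, whatever the law of the coefficients. Together, these two facts give all the moments of the local nodal volume, and lead to almost sure universality on every smooth manifold.

\subsection{Geometric and probabilistic setting}

\subsubsection{Conventions}

A \emph{window} is an interval $I\subset\R_+$ with endpoints $\lambda-\eta$ and $\lambda$. We work with a family $\W$ of windows, in which $\lambda$ is always assumed large. Limits are taken as $\lambda\to\infty$, uniformly over $I\in\W$. The positive constants $C,c$ may change from line to line, and depend neither on the window nor on the realization of the coefficients. We write $\nu(h)$ for the integral of $h$ against a measure $\nu$, and $\HH^{d-1}$ for the Hausdorff measure.

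\subsubsection{Geometric setting}

Let $\M$ be a smooth, compact, connected Riemannian manifold without boundary, of dimension $d\geq2$ and injectivity radius $\inj(\M)$. We rescale it so that its volume measure $\mu$ has mass one. Let $(\varphi_n)_{n\geq0}$ be any real orthonormal basis with $\Delta\varphi_n=-\lambda_n^2\varphi_n$ and $0=\lambda_0\leq\lambda_1\leq\cdots$. For a window $I$ we set
\[k_I(x,y)=\sum_{\lambda_n\in I}\varphi_n(x)\varphi_n(y),\qquad N=\#\{n:\lambda_n\in I\}.\]
H\"ormander's local Weyl law \cite{Ho68} states that, uniformly for nearby points $x,y$ with $s\dist(x,y)$ bounded,
\begin{equation}\label{weyl}
k_{[0,s]}(x,y)=\frac1{(2\pi)^d}\int_{|\xi|\leq s}e^{i\xi_1\dist(x,y)}\dd\xi+O\big((1+s)^{d-1}\big).
\end{equation}
In particular $k_I(x,x)\leq C(1+\eta)\lambda^{d-1}$, and the gaps $\lambda_{n+1}-\lambda_n$ are bounded. We also use two estimates of Sogge. The first one \cite{So88} is
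\begin{equation}\label{sogge}
\int_\M|\varphi_n|^p\dd\mu\leq C(1+\lambda_n),\qquad p=\frac{2(d+1)}{d-1}.
\end{equation}
The second one says that every $f$ with spectrum in $I$ satisfies
\begin{equation}\label{ball}
\int_{B(x,r)}f^2\dd\mu\leq Cr(1+\eta)\|f\|_2^2,\qquad x\in\M,\quad 0<r\leq\inj(\M).
\end{equation}
For $I=[s,s+1]$ with $s\geq1$ and $r\geq1/s$, this is the operator bound proved in \cite[(4.1)--(4.2)]{So16}. For the other values of $r$ and $s$ it follows from the bound on $k_I(x,x)$. A general window is cut into unit ones, and the Cauchy--Schwarz inequality gives the factor $1+\eta$.

Choose measurably an isometry $J_x:\R^d\to T_x\M$, and let $\Phi_x=\exp_x\circ J_x$. For $\alpha\in[0,1]$, let $\mathcal K_\alpha$ be the Fourier transform of the uniform probability measure on $\{\alpha\leq|\xi|\leq1\}\subset\R^d$, which is the unit sphere when $\alpha=1$. We say that the family $\W$ is
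\begin{itemize}
\item \emph{of order} $\tau\in[0,1]$ if $N\geq c(\lambda^\tau+\eta)\lambda^{d-1}$;
\item \emph{non-degenerate} if $k_I(x,x)\geq cN$ for all $x\in\M$;
\item \emph{isotropic}, with parameter $\alpha$, if for almost every $x\in\M$ and all $v,w\in\R^d$,
\[N^{-1}k_I\big(\Phi_x(v/\lambda),\Phi_x(w/\lambda)\big)\longrightarrow\mathcal K_\alpha(v-w).\]
\end{itemize}
A point $x$ is \emph{self-focal} if the initial directions of the geodesic loops at $x$ form a set of positive measure. The next lemma, proved in Appendix \ref{app.spec}, gives the main examples.

\begin{lemma}\label{lem.windows}
\begin{enumerate}
\item[(a)] Let $\M$ be arbitrary and $\eta_0>\pi/\inj(\M)$. The family of all windows with $\eta\geq\eta_0$ is non-degenerate of order $0$. For $0<\tau\leq1$, the family of all windows with $\eta\geq\lambda^\tau$ is non-degenerate of order $\tau$. A family along which $\eta\to\infty$ and $1-\eta/\lambda\to\alpha$ is isotropic with parameter $\alpha$.
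\item[(b)] Fix any $\eta>0$. If almost no point is self-focal, the family of windows of width $\eta$ is of order $0$ and isotropic with $\alpha=1$. If no point is self-focal, it is also non-degenerate.
\item[(c)] On a round sphere, the family of windows reduced to one frequency is of order $0$, non-degenerate and isotropic with $\alpha=1$.
\end{enumerate}
\end{lemma}

The threshold in (a) is optimal. On a round sphere, consecutive distinct frequencies differ by more than $\pi/\inj(\M)$, so there are empty windows of this width at arbitrarily high frequency.

\subsubsection{Probabilistic models}

Throughout, $(a_n)_{n\geq0}$ is a sequence of i.i.d.\ real random variables with
\[\E_a[a_0]=0,\qquad\E_a[a_0^2]=1.\]
No symmetry or regularity of their law is assumed. The random wave and its blow-up at $x\in\M$ are
\[f_I=\frac1{\sqrt N}\sum_{\lambda_n\in I}a_n\varphi_n,\qquad g_I^x(v)=f_I\big(\Phi_x(v/\lambda)\big),\quad v\in\R^d.\]
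The nodal measure is defined by
\[\nu_I(h)=\frac1\lambda\int_{\{f_I=0\}}h\dd\HH^{d-1},\]
with the convention $\nu_I=0$ if $f_I\equiv0$. Let $X$ be a point of law $\mu$, independent of the coefficients, and let $\E_X$ be the expectation with respect to $X$ alone. For fixed coefficients, $\Pi_I$ denotes the law of $(X,g_I^X)$ on $\M\times\CC^\infty(\R^d)$.

Both $\nu_I$ and $\Pi_I$ are random measures. We write $\onu_I$ and $\oPi_I$ for their expectations \emph{when the coefficients are standard Gaussian}. These deterministic measures depend only on the kernel $k_I$. For an isotropic family, $g_\infty$ denotes a centered stationary Gaussian field with covariance $\mathcal K_\alpha$, independent of $X$. By the Kac--Rice formula, its mean nodal volume per unit volume is
\[\kappa_\alpha=\frac{\E|\nabla g_\infty(0)|}{\sqrt{2\pi}}=\frac{\Gamma(\frac{d+1}2)}{\sqrt\pi\,\Gamma(\frac d2)}\left(\frac{1-\alpha^{d+2}}{(d+2)(1-\alpha^d)}\right)^{1/2},\]
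where the last factor is $d^{-1/2}$ if $\alpha=1$.

\subsection{Statement of the results and outline of the proofs}

The almost sure statements involve the moment condition
\begin{equation}\label{moment}
\E_a\Big[|a_0|^{\frac{2d}{d-1+\tau}}\Big]<\infty.
\end{equation}
It holds automatically for large bands ($\tau=1$), and it never asks for more than four moments. We begin with the Salem--Zygmund theorem.

\begin{theorem}\label{thm.clt}
Let $\W$ be of order $\tau$ and assume \eqref{moment}. Almost surely, the Prokhorov distance between $\Pi_I$ and $\oPi_I$ tends to zero. If $\W$ is isotropic, then almost surely $(X,g_I^X)$ converges in law, under the randomness of $X$ alone, to $(X,g_\infty)$ in $\M\times\CC^\infty(\R^d)$.
\end{theorem}

Our main result concerns the nodal measure.

\begin{theorem}\label{thm.main}
Let $\W$ be non-degenerate of order $\tau$. For instance, $\M$ is arbitrary and $\W$ consists of all windows with $\eta\geq\eta_0>\pi/\inj(\M)$ (for $\tau=0$) or with $\eta\geq\lambda^\tau$ (for $\tau>0$).
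\begin{enumerate}
\item[(i)] For every continuous function $h$ on $\M$ and every $1\leq q<\infty$,
\[\E_a\big[|\nu_I(h)-\onu_I(h)|^q\big]\longrightarrow0.\]
\item[(ii)] Under \eqref{moment}, almost surely, for every continuous function $h$,
\[\lim_{\Lambda\to\infty}\ \sup_{I\in\W,\ \lambda\geq\Lambda}|\nu_I(h)-\onu_I(h)|=0.\]
\item[(iii)] If $\W$ is isotropic, then $\onu_I(h)$ can be replaced by $\kappa_\alpha\mu(h)$ in (i) and (ii).
\end{enumerate}
\end{theorem}

The main theorems of \cite{Ga} correspond to Gaussian coefficients and $\eta=\lambda^\tau$ with $\tau>0$. By Lemma \ref{lem.windows}, a moment of order $2d/(d-1)$ now gives almost sure equidistribution, and in particular
\[\frac{\HH^{d-1}(\{f_I=0\})}\lambda\longrightarrow\frac{\Gamma(\frac{d+1}2)}{\sqrt{\pi d}\,\Gamma(\frac d2)},\]
in each of the following cases: on any manifold, if $\eta=o(\lambda)$ tends to infinity however slowly; on any manifold without self-focal points, for instance without conjugate points, if $\eta=1$; and for random spherical harmonics written in any orthonormal basis. Part (i) gives the asymptotics of all the moments under finite variance alone, with no analyticity.

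The moment condition cannot be weakened.

\begin{theorem}\label{thm.sharp}
Let $\M=\R^d/\mathbb Z^d$ with its basis of sines and cosines, $0\leq\tau<1$ and $I=[\lambda-\lambda^\tau,\lambda]$. If \eqref{moment} fails, then almost surely $\nu_I(\M)$ has the two distinct limit points $\kappa_1$ and $1/\pi$.
\end{theorem}

For analytic metrics, non-degeneracy is not needed and the convergence can be quantified.

\begin{theorem}\label{thm.analytic}
Let the metric be real analytic, let $\W$ be isotropic of order $\tau$, and let $h$ be continuous. Then $\nu_I(h)\to\kappa_\alpha\mu(h)$ in $L^q$ for every $q<\infty$, and almost surely under \eqref{moment}. If $\E_a[e^{ta_0^2}]<\infty$ for some $t>0$, then for every $\eps>0$ there are $C,c>0$ such that
\[\PP_a\big(|\nu_I(h)-\kappa_\alpha\mu(h)|>\eps\big)\leq Ce^{-cN}.\]
\end{theorem}

On an analytic manifold with aperiodic geodesic flow, almost no point is self-focal (a result of Zelditch, see \cite{KSW}). The theorem therefore covers unit windows on all such manifolds. It also gives exponential concentration for the nodal length of random spherical harmonics, a problem mentioned in \cite{MRV}. For trigonometric polynomials on the circle, exponential concentration is due to Nguyen and Zeitouni \cite{NZ}.

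\begin{remark}
One case is left open. On a non-analytic manifold with self-focal points, windows of fixed width at most $\pi/\inj(\M)$ may form a degenerate family of order $0$. Theorem \ref{thm.clt} applies to it, but we do not obtain the asymptotics of the nodal volume.
\end{remark}

We finally state the deterministic estimate behind Theorem \ref{thm.main}. Let $\Bh(x,r)$ be the ball of center $(x,0)$ and radius $r$ in the Riemannian product $\M\times\R$.

\begin{theorem}\label{thm.det}
There is $\rho_0\in\,]0,\inj(\M)/8[$, and for each $\eps>0$ a constant $C_\eps$, with the following property. Let $x\in\M$, $0<\rho\leq\rho_0$ and $D\geq1$. Let $u\not\equiv0$ be harmonic in $\Bh(x,8\rho)$, even in the last variable, and such that
\[\sup_{\Bh(x,8\rho)}|u|\leq e^D\sup_{\Bh(x,\rho)}|u|.\]
Then
\begin{equation}\label{local}
\HH^{d-1}\big(\{u(\cdot,0)=0\}\cap B(x,\rho)\big)\leq C_\eps e^{\eps D}\rho^{d-1}.
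\end{equation}
Moreover, every $f\not\equiv0$ with spectrum in $[0,\lambda]$ satisfies
\begin{equation}\label{global}
\HH^{d-1}(\{f=0\})\leq C_\eps e^{\eps\lambda}.
\end{equation}
\end{theorem}

The general plan is that of \cite{AP,Ga}: a central limit theorem at a random point, followed by the uniform integrability of the local nodal volume. In Section \ref{sec.clt} we prove Theorem \ref{thm.clt} by concentration of measure, a tool brought to nodal geometry by Nazarov and Sodin \cite{NS}. The use of \eqref{sogge} to check Lindeberg's condition is taken from \cite{KSW}.

Section \ref{sec.nodal} deals with the nodal volume, which we control through the doubling index of a harmonic extension, as in \cite{Li,JL,SW}. A value $f_I(x)$ may depend on very few coefficients, so pointwise anti-concentration is not available. We use instead the $L^2$ norm on a ball of $R$ wavelengths, which by \eqref{ball} is small with probability $O(e^{-cR})$. Related small scale concentration estimates for Gaussian and spherical ensembles appear in \cite{HT,MW}.

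Theorem \ref{thm.det} is proved in Appendix \ref{app.det}. At scales below $e^{-\eps D}$, the function is very close to holomorphic functions. We show that the total mass of their complex zeros is almost monotone from one scale to the next.

\section{Salem--Zygmund CLT for general coefficients}\label{sec.clt}

From now on $\W$ is of order $\tau$, so that $k_I(x,x)\leq CN$ and $N\geq c\lambda^{d-1}\geq c\lambda$. For a vector $a=(a_n)_{\lambda_n\in I}$ with Euclidean norm $|a|$, we have $\|f_I\|_2^2=|a|^2/N$.

Shrinking a window to the convex hull of the frequencies that it contains leaves $f_I$ unchanged and multiplies $\lambda$ by $1+O(1/\lambda)$. Since dilations act continuously on $\CC^\infty(\R^d)$, and the measures $\oPi_I$ are tight by Lemma \ref{lem.Y} below, this affects neither the hypotheses nor the conclusions of the theorems. When using the Borel--Cantelli lemma we may thus assume that
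\begin{equation}\label{count}
\#\{I\in\W:\lambda\leq\Lambda\}\leq C\Lambda^{2d}.
\end{equation}

\subsection{Tightness and convergence in the mean}

The function
\[u(x,t)=\frac1{\sqrt N}\sum_{\lambda_n\in I}a_n\cosh(\lambda_nt)\varphi_n(x)\]
is harmonic on $\M\times\R$, even in $t$, and equal to $f_I$ at $t=0$. We measure its growth around $x$ by
\[Y(x)=\sup_{R\geq1}\ e^{-2R}\sup_{\Bh(x,R/\lambda)}|u|.\]

\begin{lemma}\label{lem.Y}
For every $k\geq1$ and every vector $a$,
\[\|g_I^x\|_{\CC^k(B(0,k))}\leq C_kY(x),\qquad\E_X[Y(X)^2]\leq C|a|^2/N.\]
Moreover $\E_a[Y(x)^2]\leq C$ for all $x$. In particular, the laws of the fields $g_I^x$ under $\PP_a$, for $x\in\M$ and $I\in\W$, form a tight family on $\CC^\infty(\R^d)$.
\end{lemma}

\begin{proof}
Interior elliptic estimates at scale $1/\lambda$ give the first inequality, as well as
\begin{equation}\label{submean}
\sup_{\Bh(x,R/\lambda)}|u|^q\leq C_q\lambda^{d+1}\int_{\Bh(x,(R+1)/\lambda)}|u|^q,\qquad q\geq2.
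\end{equation}
Take $q=2$ and integrate in $x$. Since $\|u(\cdot,t)\|_2^2\leq e^{2\lambda|t|}|a|^2/N$, the result is at most $CR^{d+1}e^{2R}|a|^2/N$. Multiplying by $e^{-4R}$ and summing over the integers $R\geq1$ gives the second inequality. The third is obtained in the same way from $\E_a[u(y,t)^2]\leq e^{2\lambda|t|}k_I(y,y)/N\leq Ce^{2\lambda|t|}$. Tightness follows from the Arzel\`a--Ascoli theorem.
\end{proof}

The lemma applies to Gaussian coefficients, so the family $(\oPi_I)$ is tight. If $\W$ is isotropic, convergence of the covariances and dominated convergence show that $\oPi_I$ tends to the law of $(X,g_\infty)$.

We call \emph{test function} a bounded function $F$ on $\M\times\CC^\infty(\R^d)$ such that, for some $k$,
\[|F(x,g)-F(y,g')|\leq C\big(\dist(x,y)+\|g-g'\|_{\CC^k(B(0,k))}\big).\]
We fix a sequence $(F_i)_{i\geq1}$ of test functions that determines convergence in law.

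\begin{lemma}\label{lem.mean}
For every test function $F$, we have $\E_a[\Pi_I(F)]-\oPi_I(F)\to0$.
\end{lemma}

\begin{proof}
Let $k$ be attached to $F$ and let $p$ be as in \eqref{sogge}. Applying \eqref{submean} to each $\cosh(\lambda_nt)\varphi_n(x)$, we get
\[\sum_{\lambda_n\in I}\E_X\Big[\sup_{B(X,k/\lambda)}\big|\varphi_n/\sqrt N\big|^p\Big]\leq C\lambda N^{1-p/2}=C\lambda N^{-\frac2{d-1}}\leq\frac C\lambda.\]
Hence, for $x$ outside a set $E_I$ of measure $O(\lambda^{-1/2})$, all the functions $\varphi_n/\sqrt N$ of the window are bounded by $\lambda^{-1/(2p)}$ on $B(x,k/\lambda)$.

Take any sequence of windows with $\lambda\to\infty$, and points $x_I\notin E_I$. After extraction, the points converge, and so do the laws of $g_I^{x_I}$ for the given coefficients and for Gaussian ones. By Lindeberg's theorem the two limits have the same finite dimensional marginals on $B(0,k)$. Thus the difference between $\E_a[F(x,g_I^x)]$ and its Gaussian counterpart tends to zero uniformly in $x\notin E_I$. We conclude by integrating in $x$.
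\end{proof}

\subsection{Concentration estimates}

\begin{lemma}\label{lem.conc}
Let $b$ be a random vector with independent coordinates in $[-L,L]$, and let $\Psi:\R^N\to\R$ be $N^{-1/2}$-Lipschitz. For all $s>0$,
\[\PP\big(|\Psi(b)-\E\Psi(b)|>s\big)\leq2\exp\Big(-\frac{Ns^4}{32L^4}\Big).\]
\end{lemma}

\begin{proof}
For $y,z\in[-L,L]^N$,
\[|\Psi(y)-\Psi(z)|\leq\Big(\frac{2L}N\|y-z\|_{\ell^1}\Big)^{1/2}\leq\frac s4+\frac{2L}{sN}\|y-z\|_{\ell^1}.\]
So $\widetilde\Psi(y)=\inf_z\big(\Psi(z)+\frac{2L}{sN}\|y-z\|_{\ell^1}\big)$, with $z$ ranging over the cube, lies between $\Psi(y)-s/4$ and $\Psi(y)$. It varies by at most $4L^2/(sN)$ when one coordinate is changed. McDiarmid's bounded differences inequality for $\widetilde\Psi$, with deviation $s/2$, gives the result.
\end{proof}

The moment condition is used only through the next lemma, a form of the law of large numbers for delayed sums \cite{Ch}.

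\begin{lemma}\label{lem.lln}
Let $r=d/(d-1+\tau)$, and let $(\xi_n)$ be i.i.d.\ and non-negative with $\E[\xi_0^r]<\infty$. Almost surely,
\[\limsup\frac1N\sum_{\lambda_n\in I}\xi_n\leq C\,\E[\xi_0],\]
where $C$ does not depend on the law of $\xi_0$.
\end{lemma}

\begin{proof}
Let $m>\E[\xi_0]$, and let $S_\ell$ be a sum of $\ell$ of the variables. Since $r\geq1$, the Baum--Katz theorem \cite{BK} gives $\sum_\ell\ell^{r-2}\PP(S_\ell>m\ell)<\infty$. Put $\ell_j=\lceil2^{jd/r}\rceil$, and cover the indices $n$ such that $\lambda_n\leq2^j$ by $O(\ell_j^{r-1})$ consecutive blocks of length $\ell_j$. We have
\[\ell_j^{r-1}\PP(S_{\ell_j}>2m\ell_j)\leq C\sum_{\ell=\ell_j}^{2\ell_j}\ell^{r-2}\PP(S_\ell>m\ell),\]
which is summable in $j$. Almost surely, for large $j$, every block therefore has sum at most $2m\ell_j$. A window with $2^{j-1}<\lambda\leq2^j$ meets at most $N/\ell_j+2$ blocks, and satisfies $N\geq c\ell_j$.
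\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.clt}]
Let $F$ be a test function, and view $\Pi_I(F)$ as a function $\Psi(a)$ of the coefficients. By Lemma \ref{lem.Y} and linearity, $\Psi$ is $CN^{-1/2}$-Lipschitz. Let $b_n=a_n\one_{|a_n|\leq L}$ and $\xi_n=a_n^2\one_{|a_n|>L}$. Then
\begin{equation}\label{split}
|\Psi(a)-\E_a\Psi(a)|\leq|\Psi(b)-\E_a\Psi(b)|+C\Big(\frac1N\sum_{\lambda_n\in I}\xi_n\Big)^{1/2}+C\,\E_a[\xi_0]^{1/2}.
\end{equation}
The first term on the right tends to zero almost surely, by Lemma \ref{lem.conc}, \eqref{count} and the Borel--Cantelli lemma. By Lemma \ref{lem.lln}, the upper limit of the other two is at most $C\E_a[\xi_0]^{1/2}$, which tends to zero as $L\to\infty$. With Lemma \ref{lem.mean}, we obtain that almost surely $\Pi_I(F_i)-\oPi_I(F_i)\to0$ for all $i$. On this event, $\Pi_I$ has the same limit as $\oPi_I$ along every sequence of windows on which the latter converges. The tightness of $(\oPi_I)$ ends the proof.
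\end{proof}

\begin{remark}\label{rem.modes}
Without \eqref{moment}, Markov's inequality in \eqref{split} shows that $\Pi_I(F)-\oPi_I(F)\to0$ in probability. If $\E_a[e^{ta_0^2}]<\infty$, Chernoff's bound for $\sum\xi_n$ gives instead $\PP_a(|\Pi_I(F)-\oPi_I(F)|>\eps)\leq Ce^{-cN}$, with constants depending on $F$ and $\eps$.
\end{remark}

\section{Almost sure universality of nodal volume}\label{sec.nodal}

In this section we use Theorem \ref{thm.det} freely. In particular, all nodal measures are finite.

\subsection{Stochastic representation and passage to the limit}

Fix a smooth radial function $\theta\geq0$ of integral one, supported in the open unit ball of $\R^d$. For $g\in\CC^\infty(\R^d)$ let
\[Z(g)=\int_{\{g=0\}}\theta\dd\HH^{d-1},\]
with the convention $Z(0)=0$. On the unit ball, the map $v\mapsto\Phi_x(v/\lambda)$ multiplies distances by $\lambda^{-1}(1+O(\lambda^{-1}))$. Viewing $\theta$ as a function of the radius, we get
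\begin{equation}\label{Zloc}
Z(g_I^x)=\big(1+O(\lambda^{-1})\big)\lambda^d\int_\M\theta\big(\lambda\dist(x,y)\big)\dd\nu_I(y).
\end{equation}
For continuous $h$, the integral $\lambda^d\int h(x)\theta(\lambda\dist(x,y))\dd\mu(x)$ tends to $h(y)$ uniformly in $y$. Fubini's theorem then gives a smoothed form of \cite[Lemma 3.1]{Ga}:
\begin{equation}\label{repr}
\nu_I(h)=\Pi_I(hZ)+o(1)\,\Pi_I(Z).
\end{equation}
Here $hZ$ is the function $(x,g)\mapsto h(x)Z(g)$, and $o(1)$ is uniform in the coefficients.

We call a law $\Pi$ on $\M\times\CC^\infty(\R^d)$ \emph{regular} if zero is a regular value of $\Pi$-almost every $g$. By the implicit function theorem, $Z$ is continuous at every such $g$. If a sequence of laws $P_j$ converges to a regular law $\Pi$, the continuous mapping theorem gives
\begin{equation}\label{cmt}
P_j\big(h\min(Z,T)\big)\longrightarrow\Pi\big(h\min(Z,T)\big)\qquad\text{for all }T>0.
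\end{equation}
If moreover
\begin{equation}\label{ui}
\lim_{T\to\infty}\limsup_jP_j(Z\one_{Z>T})=0,
\end{equation}
then $\Pi(Z)<\infty$ and $P_j(hZ)\to\Pi(hZ)$.

\begin{lemma}\label{lem.regular}
If $\W$ is non-degenerate or isotropic, every limit point of $(\oPi_I)$ is regular.
\end{lemma}

\begin{proof}
Let $g$ be a smooth centered Gaussian field with everywhere positive variance. Given $v_0$, write $g=g(v_0)k+\widetilde g$, where $\widetilde g$ is independent of $g(v_0)$, and $k$ is smooth, deterministic and positive near $v_0$. If $g$ has a singular zero near $v_0$, then $-g(v_0)$ is a critical value of $\widetilde g/k$. By Sard's theorem this has probability zero. Hence zero is almost surely a regular value of $g$. This settles the isotropic case.

In the non-degenerate case, take Gaussian coefficients and consider the closure of the set of laws of the fields $g_I^x$. It is compact, and consists of centered Gaussian laws with variance at least $c$ at every point. The mixtures of its elements form a closed set, which contains the second marginal of every $\oPi_I$, hence that of every limit point.
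\end{proof}

\subsection{Small ball estimates for the random field}

In this subsection and the next, $\W$ is non-degenerate. Let $R_*=\lfloor\rho_0\lambda\rfloor$. For integers $1\leq R\leq R_*$ and a constant $\eps_0>0$, we set
\[\|f\|_{x,R}^2=\frac1{\mu(B(x,R/\lambda))}\int_{B(x,R/\lambda)}f^2\dd\mu,\qquad A_R=\{x\in\M:\|f_I\|_{x,R}\leq\eps_0\}.\]
The following lemma does not require \eqref{moment}.

\begin{lemma}\label{lem.small}
There are $\eps_0,c_1>0$ such that $\E_a[\mu(A_R)]\leq2e^{-c_1R}$ for all $R\leq R_*$. Moreover, almost surely, for all windows with $\lambda$ large enough and all $R\leq R_*$,
\[\mu(A_R)\leq3e^{-c_1R}.\]
\end{lemma}

\begin{proof}
Choose $L$ such that the law of $a_0$ conditioned on $|a_0|\leq L$ is defined and is not a point mass. Let $a_n'=a_n$ if $|a_n|>L$. Otherwise, draw $a_n'$ independently from this conditioned law. Given the $\sigma$-field $\mathcal G$ generated by the variables $a_n\one_{|a_n|>L}$, the vectors $a$ and $a'$ are independent and have the same law. The vector $b=a-a'$ has i.i.d.\ centered coordinates, bounded by $2L$, of variance $s^2>0$. Let $f_b$ be the wave with coefficients $b$, and let $A_R'$ be the set associated with $a'$. Note that $\|f_b\|_{x,R}\leq2\eps_0$ for $x\in A_R\cap A_R'$.

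Write $\|f_b\|_{x,R}^2=\langle Qb,b\rangle$ with $Q$ positive semi-definite. Non-degeneracy and \eqref{ball} give
\[\tr Q\geq c,\qquad\|Q\|\leq C\Big(\frac R\lambda\Big)^{1-d}\frac{1+\eta}N\leq CR^{1-d}\leq\frac CR.\]
The Hanson--Wright inequality \cite{RV} states that
\[\PP\big(|\langle Qb,b\rangle-s^2\tr Q|>t\big)\leq2\exp\Big(-c\min\Big(\frac{t^2}{\tr Q^2},\frac t{\|Q\|}\Big)\Big).\]
We take $t=\frac12s^2\tr Q$ and use $\tr Q^2\leq\|Q\|\tr Q$. For suitable $\eps_0,c_0>0$, this yields
\begin{equation}\label{hw}
\PP\big(\|f_b\|_{x,R}\leq3\eps_0\big)\leq2e^{-2c_0R}.
\end{equation}
It follows that
\[\PP(x\in A_R)^2\leq\E\big[\PP(x\in A_R\mid\mathcal G)^2\big]=\PP(x\in A_R\cap A_R')\leq2e^{-2c_0R},\]
so $\E_a[\mu(A_R)]\leq2e^{-c_0R}$. We set $C_0=(4d+4)/c_0$ and $c_1=1/(10C_0)\leq c_0/2$. The first assertion follows.

Let $\delta=3e^{-c_1R}$ and $\mathcal E=\{\mu(A_R)>\delta\}$. If $R\geq C_0\log\lambda$, Markov's inequality gives $\PP(\mathcal E)\leq\lambda^{-2d-2}$. Suppose now that $R<C_0\log\lambda$, so that $\delta\geq\lambda^{-1/10}$. Take a Lipschitz function $\chi$ on $\R_+$ with $\one_{[0,2\eps_0]}\leq\chi\leq\one_{[0,3\eps_0]}$, and let
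\[\Psi(b)=\E_X\big[\chi(\|f_b\|_{X,R})\big].\]
Then $\mu(A_R\cap A_R')\leq\Psi(b)\leq1$, and $\E\Psi(b)\leq\delta^2/4$ by \eqref{hw}. Since $\E_X[\|f_b\|_{X,R}^2]\leq C|b|^2/N$, the function $\Psi$ is $CN^{-1/2}$-Lipschitz, uniformly in $R$. By Lemma \ref{lem.conc},
\[\PP\big(\Psi(b)>\delta^2/2\big)\leq2e^{-cN\delta^8}.\]
Let $\mathcal E'=\{\mu(A_R')>\delta\}$ and $P=\PP(\mathcal E\mid\mathcal G)$. Conditional independence and Jensen's inequality give
\[\E\big[\one_{\mathcal E\cap\mathcal E'}\,\mu(A_R\cap A_R')\mid\mathcal G\big]=\int_\M\PP\big(\mathcal E\cap\{x\in A_R\}\mid\mathcal G\big)^2\dd\mu(x)\geq\delta^2P^2.\]
As $\PP(\mathcal E\cap\mathcal E')=\E[P^2]$, taking expectations yields
\[\delta^2\E[P^2]\leq\tfrac12\delta^2\E[P^2]+\PP\big(\Psi(b)>\delta^2/2\big).\]
Therefore $\PP(\mathcal E)^2\leq\E[P^2]\leq4\lambda^{1/5}\exp(-c\lambda^{1/5})$. In both ranges of $R$, the bounds on $\PP(\mathcal E)$ are summable over $R\leq R_*$ and $I\in\W$, by \eqref{count}.
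\end{proof}

\subsection{Uniform moment estimates for the nodal volume}

\begin{lemma}\label{lem.moments}
For every $q\geq1$ we have $\E_a[\Pi_I(Z^q)]\leq C_q$. Moreover, almost surely, for all windows with $\lambda$ large enough,
\begin{equation}\label{Zq}
\Pi_I(Z^q)\leq C_q\big(1+\|f_I\|_2^2\big).
\end{equation}
\end{lemma}

\begin{proof}
Let $R(x)$ be the least integer $1\leq R\leq R_*$ such that $x\notin A_R$, and $R(x)=R_*+1$ if there is none. We claim that for every $\eps>0$,
\begin{equation}\label{Zbound}
Z(g_I^x)\leq C_\eps e^{\eps R(x)}(1+Y(x))^\eps.
\end{equation}
We may assume $f_I\not\equiv0$. If $R=R(x)\leq R_*$, then
\[\sup_{\Bh(x,R/\lambda)}|u|\geq\eps_0,\qquad\sup_{\Bh(x,8R/\lambda)}|u|\leq e^{16R}Y(x).\]
We apply \eqref{local} with $\rho=R/\lambda$ and $D=16R+\log(1+Y(x)/\eps_0)$. By \eqref{Zloc} this gives $Z(g_I^x)\leq C_\eps R^{d-1}e^{\eps D}$. If $R(x)=R_*+1$, then $R(x)\geq\rho_0\lambda$, and \eqref{global} gives $Z(g_I^x)\leq C_\eps\lambda^{d-1}e^{\eps\lambda}$. As $\eps$ is arbitrary, \eqref{Zbound} follows in both cases.

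Choosing $\eps$ small in terms of $q$, we obtain
\[Z(g_I^x)^q\leq C_q\big(e^{c_1R(x)/2}+Y(x)^2\big).\]
Since $\{x:R(x)>R\}\subset A_R$, Lemma \ref{lem.Y} gives
\[\Pi_I(Z^q)\leq C_q\Big(1+\sum_{R\leq R_*}e^{c_1R/2}\mu(A_R)+\|f_I\|_2^2\Big).\]
Both assertions now follow from Lemma \ref{lem.small}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.main}]
By tightness, it is enough to argue along an arbitrary sequence of windows for which $\lambda\to\infty$ and $\oPi_I$ converges to some law $\Pi$. This law is regular by Lemma \ref{lem.regular}. Lemma \ref{lem.moments} for Gaussian coefficients gives $\oPi_I(Z^2)\leq C$, hence \eqref{ui}. Taking the expectation in \eqref{repr}, we get $\onu_I(h)\to\Pi(hZ)$. If $\W$ is isotropic, this limit is $\mu(h)\E[Z(g_\infty)]=\kappa_\alpha\mu(h)$, so (iii) follows from (i) and (ii).

Assume \eqref{moment}. There is an event of probability one, which depends neither on $h$ nor on the sequence of windows, on which the conclusion of Theorem \ref{thm.clt} holds, \eqref{Zq} holds with $q=2$, and $\limsup\|f_I\|_2<\infty$. For the last point we use Lemma \ref{lem.lln} with $\xi_n=a_n^2$. On this event $\Pi_I\to\Pi$ and \eqref{ui} holds. By \eqref{repr}, $\nu_I(h)\to\Pi(hZ)$, which proves (ii).

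Without \eqref{moment}, Remark \ref{rem.modes} provides a further subsequence along which $\Pi_I\to\Pi$ almost surely, so that \eqref{cmt} holds. Lemma \ref{lem.moments} gives $\E_a[\Pi_I(Z\one_{Z>T})]\leq C/T$. Hence $\nu_I(h)\to\Pi(hZ)$ in probability. By the same lemma and Jensen's inequality, $\nu_I(h)$ is bounded in every $L^q$. This proves (i).
\end{proof}

\subsection{Optimality of the moment condition}

\begin{proof}[Proof of Theorem \ref{thm.sharp}]
The torus has no self-focal point, so the family is non-degenerate, isotropic and of order $\tau$. By Theorem \ref{thm.main}, $\nu_I(\M)\to\kappa_1$ in probability, hence almost surely along a subsequence. If $G$ is a standard Gaussian vector of $\R^d$, then $|G|/\sqrt d>\frac1d\sum|G_i|$ almost surely. Thus $\kappa_1=\E|G|/\sqrt{2\pi d}>1/\pi$.

Consider the windows $I_j$ with $\lambda=(2j)^{1/(1-\tau)}$. They are pairwise disjoint for large $j$, and contain $N_j\asymp j^{(d-1+\tau)/(1-\tau)}$ frequencies. The sum of those $N_j$ that are smaller than $y$ is of order $y^{d/(d-1+\tau)}$. The failure of \eqref{moment} therefore implies
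\[\sum_jN_j\,\PP_a(a_0^2>AN_j)=\infty\qquad\text{for every }A>2.\]
Consider the event that one coefficient of $I_j$ satisfies $a_n^2>AN_j$, while the squares of the others sum to at most $2N_j$. The index $n$ is then unique, so by Markov's inequality the event has probability at least $\frac12N_j\PP_a(a_0^2>AN_j)$. These events are independent, so infinitely many of them occur. Letting $A\to\infty$, we find almost surely a sequence of windows along which
\[f_I=S\varphi_n+w,\qquad|S|\to\infty,\qquad\|w\|_2^2\leq2.\]
Take $J_x=\mathrm{Id}$. By Lemma \ref{lem.Y} applied to $w$, after extraction $g_I^X/S$ converges in law to $v\mapsto\sqrt2\cos(\langle e,v\rangle+U)$, with $|e|=1$ and $U$ uniform on $[0,2\pi]$. This limit is regular, and the mean of $Z$ under it is $1/\pi$.

It remains to check \eqref{ui}. Let $Y_w$ be the function $Y$ associated with $w$, and let $E=\{x:Y_w(x)>|S|/100\}$. Then $\mu(E)\leq C/S^2$. For large $\lambda$, the supremum of $|\varphi_n|$ on any ball of radius $1/\lambda$ is at least $1$. For $x\notin E$ we thus have $\sup_{B(x,1/\lambda)}|f_I|\geq|S|/2$ and $Y(x)\leq2|S|$, and \eqref{local} gives $Z(g_I^x)\leq C$. On $E$ we use the Cauchy--Schwarz inequality and \eqref{Zq}:
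\[\E_X\big[Z(g_I^X)^2\one_E(X)\big]\leq\mu(E)^{1/2}\,\Pi_I(Z^4)^{1/2}\leq C|S|^{-1}(1+S^2)^{1/2}\leq C.\]
Hence $\nu_I(\M)\to1/\pi$ along this sequence.
\end{proof}

\subsection{The analytic case}

For an analytic metric, \eqref{local} and \eqref{global} hold with right-hand sides $CD\rho^{d-1}$ and $C\lambda$. This is classical \cite{DF,Li,JL}; see also Remark \ref{rem.analytic}. These bounds make uniform integrability automatic, as the following deterministic statement shows.

\begin{lemma}\label{lem.analytic}
Let the metric be analytic. Consider a sequence of windows with $\lambda\to\infty$, and of coefficient vectors such that $\|f_I\|_2$ is bounded and $\Pi_I$ converges to the law of $(X,g_\infty)$. Then $\nu_I(h)\to\kappa_\alpha\mu(h)$ for every continuous $h$.
\end{lemma}

\begin{proof}
We only have to prove \eqref{ui}. Fix a small $\delta>0$ and consider the closed set
\[G=\{y\in\M:|f_I(y)|\geq\delta,\ Y(y)\leq1/\delta\}.\]
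Since $f_I(X)$ is asymptotically standard Gaussian, Lemma \ref{lem.Y} gives $\mu(\M\setminus G)\leq C\delta$ for large $\lambda$. For $y\in G$ and $1/\lambda\leq\rho\leq\rho_0$, the linear form of \eqref{local} applies with $D=16\lambda\rho+2\log(1/\delta)$. It gives
\begin{equation}\label{good}
\nu_I(B(y,\rho))\leq C\rho^d\log(1/\delta).
\end{equation}
Let $r_x=\dist(x,G)$ and $U=\{x:r_x>1/\lambda\}$. The balls $B(x,r_x)$ avoid $G$, so $r_x\leq C\delta^{1/d}\leq\rho_0/6$. Vitali's lemma provides disjoint balls $B(x_i,r_{x_i})$, with $x_i\in U$, whose fivefold enlargements cover $U$. Each enlargement lies in a ball of radius $6r_{x_i}$ centered on $G$. By \eqref{good},
\[\nu_I(U)\leq C\log(1/\delta)\sum_ir_{x_i}^d\leq C\delta\log(1/\delta).\]
If $r_x\leq2/\lambda$, then \eqref{Zloc} and \eqref{good} give $Z(g_I^x)\leq T:=C\log(1/\delta)$. Otherwise $B(x,1/\lambda)\subset U$. Integrating \eqref{Zloc}, we get $\Pi_I(Z\one_{Z>T})\leq C\nu_I(U)\leq C\delta\log(1/\delta)$, and \eqref{ui} follows as $\delta\to0$.
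\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.analytic}]
The almost sure statement follows from Theorem \ref{thm.clt} and Lemmas \ref{lem.lln} and \ref{lem.analytic}. Next, fix $h$ and $\eps$. There is an integer $m$ such that the conditions
\[\lambda\geq m,\qquad\|f_I\|_2\leq2,\qquad\max_{i\leq m}|\Pi_I(F_i)-\oPi_I(F_i)|\leq1/m\]
imply $|\nu_I(h)-\kappa_\alpha\mu(h)|\leq\eps$. Indeed, counterexamples for every $m$ would contradict Lemma \ref{lem.analytic}. By Remark \ref{rem.modes} and the law of large numbers, these conditions fail with probability $o(1)$. This gives convergence in probability, and in $L^q$ because $\nu_I(\M)\leq C$. If $\E_a[e^{ta_0^2}]<\infty$, the same remark and Chernoff's bound show that they fail with probability at most $Ce^{-cN}$.
\end{proof}

\appendix

\section{Proof of the spectral lemma}\label{app.spec}

\begin{proof}[Proof of Lemma \ref{lem.windows}]
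(a) We use a classical construction of band-limited minorants. Let $\iota=\inj(\M)$. The infimum of $\|\psi'\|_2/\|\psi\|_2$ over the real even functions $\psi\in\CC_c^\infty(]-\iota,\iota[)$ is $\pi/(2\iota)$. We can thus choose $\psi$ with $\|\psi'\|_2<\frac12\eta_0\|\psi\|_2$. The Schwartz function
\[\varrho(s)=\big(\tfrac14\eta_0^2-s^2\big)\widehat\psi(s)^2\]
has positive integral by Plancherel's identity. It is at most $C\one_{[-\eta_0/2,\eta_0/2]}$, and its Fourier transform has compact support in $]-2\iota,2\iota[$. No geodesic loop is shorter than $2\iota$, so the diagonal of the kernel of $e^{it\sqrt{-\Delta}}$ is smooth for $0<|t|<2\iota$. The expansion of its singularity at $t=0$ \cite[\S2]{DG} gives, uniformly in $x$,
\[\sum_n\varrho(s-\lambda_n)\varphi_n(x)^2=\frac{|\mathbb S^{d-1}|}{(2\pi)^d}\,s^{d-1}\int_\R\varrho+O(s^{d-2}).\]
So $k_J(x,x)\geq cs^{d-1}$ for any interval $J$ of width $\eta_0$ centered at a large $s$. A window of width $\eta\geq\eta_0$ contains at least $c(1+\eta)$ disjoint such intervals within $[\lambda/2,\lambda]$. Hence $k_I(x,x)\asymp(1+\eta)\lambda^{d-1}\asymp N$, which proves the first two assertions. The third follows from \eqref{weyl}, whose remainder is $o(N)$ when $\eta\to\infty$.

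(b) Canzani and Hanin \cite{CH15} proved that if $x_0$ is not self-focal and $r_s\to0$, the remainder in \eqref{weyl} is $o(s^{d-1})$ uniformly for $x,y\in B(x_0,r_s)$. If this applies to almost every point, dominated convergence gives $N\sim(2\pi)^{-d}|\mathbb S^{d-1}|\eta\lambda^{d-1}$, and isotropy follows. If it applies to every point, then $k_I(x_I,x_I)/N\to1$ along every convergent sequence of points $x_I$. By compactness the convergence is uniform.

(c) On the sphere $k_I(x,x)=N\asymp\lambda^{d-1}$ by symmetry, and isotropy is the Mehler--Heine formula for Gegenbauer polynomials.
\end{proof}

\section{Proof of the subexponential bound}\label{app.det}

The global bound \eqref{global} follows from \eqref{local}. Indeed, cover $\M$ by finitely many balls $B$ of radius $\rho_0$. The spectral inequality of Jerison and Lebeau \cite{JL} states that $\|f\|_2\leq Ce^{C\lambda}\|f\|_{L^2(B)}$. The even harmonic extension of $f$ is bounded by $Ce^{C\lambda}\|f\|_2$ for $|t|\leq8\rho_0$. So \eqref{local} applies on each ball with $D=C(1+\lambda)$.

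We now prove \eqref{local}. Take normal coordinates at the center of the ball and dilate them by $1/\rho$. For $\rho_0$ small, we obtain on $B(0,8)\subset\R^d$ a metric which is close to the Euclidean one, and whose derivatives of each order are bounded in terms of $\M$ only. From now on all balls are Euclidean, and $\Bc$ denotes balls of $\Cx^d$. We normalize $u$ by $\sup_{\Bh(0,8)}|u|=1$, and set
\[f=u(\cdot,0),\qquad m(x,r)=\sup_{\Bh(x,r)}|u|.\]
We fix a large integer $K$. \emph{In this appendix the constants $C,c$ depend only on $\M$. Dependence on $K$ is shown by a subscript.}

\subsection{Holomorphic approximation}

We use three classical facts on elliptic equations. First, the almost monotonicity of the frequency and the three balls inequality \cite{GL} give, for $|x|\leq4$ and $0<r\leq1$,
\begin{equation}\label{doubling}
m(x,1)\geq e^{-CD},\qquad m(x,2r)\leq e^{CD}m(x,r).
\end{equation}
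In particular $|\log m(x,r)|\leq CD\log(2/r)$. Also, the suprema of $|u|$ on two balls of radii comparable to $r$, at distance $O(r)$, differ by a factor at most $e^{CD}$.

Second, the Cauchy problem is H\"older stable \cite[Lemma 4.3]{Li}, \cite{ARRV}. Since $\partial_tu(\cdot,0)=0$, this means that for some $\beta\in\,]0,1[$ depending only on $\M$,
\[m(x,r/4)\leq C\Big(\sup_{B(x,r/2)}\big(|f|+r|\nabla f|\big)\Big)^\beta m(x,r)^{1-\beta}.\]
By interpolation and interior estimates for the second derivatives, the supremum on the right is at most $C\big(m(x,2r)\sup_{B(x,r)}|f|\big)^{1/2}$. With \eqref{doubling} we obtain
\begin{equation}\label{cauchy}
\sup_{B(x,r)}|f|\geq e^{-CD}m(x,r).
\end{equation}

Third, consider a uniformly elliptic equation of second order whose coefficients extend to bounded holomorphic functions on the complex ball of radius $2$. A solution bounded by $1$ on the real unit ball extends holomorphically to a complex ball of radius $c_*$, where it is bounded by a constant \cite{MN}. The radius and the constant depend only on the dimension, the ellipticity and the bound on the coefficients.

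We set
\[r_0=\min\big(c_K,e^{-C_1D/K}\big),\]
where $c_K>0$ is small enough, and $C_1$ is large enough but independent of $K$. Thus $r^K\leq e^{-C_1D}$ for $r\leq r_0$. The choice of $C_1$ allows the powers $r^{cK}$ to absorb the finitely many factors $e^{CD}$ that we shall meet.

\begin{lemma}\label{lem.approx}
For $|x|\leq3$ and $r\leq r_0$, there is a holomorphic function $F_{x,r}$ on $\Bc(x,200r)$ such that
\[|F_{x,r}|\leq e^{CD}m(x,r),\qquad\text{and}\qquad|F_{x,r}-f|\leq r^Km(x,r)\ \text{ on }B(x,200r).\]
The same function can be used for all points $x$ in a cell of a cubic grid whose cells have diameter $r$.
\end{lemma}

\begin{proof}
Let $y$ be the center of the cell and $s=201r/c_*$. The function $w(v,t)=u(y+sv,st)$ solves $Lw=0$, with
\[L=\partial_t^2+\sum_{j,k}A_{jk}(y+sv)\partial_j\partial_k+s\sum_jb_j(y+sv)\partial_j,\]
where $A_{jk}$ and $b_j$ are the coefficients of the Laplacian. Define $\widetilde L$ by replacing each coefficient with its Taylor polynomial of degree $2K$ at $v=0$. On $\Bc(0,2)$, these polynomials differ from their constant terms by at most $C_Kr$. For $r\leq c_K$, the third fact therefore applies to $\widetilde L$ with constants independent of $K$.

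Let $\widetilde w$ solve $\widetilde L\widetilde w=0$ in the unit ball, with $\widetilde w=w$ on its boundary. In this ball, interior estimates for $w$ give
\[|\widetilde L(w-\widetilde w)|=|(\widetilde L-L)w|\leq C_Kr^{2K+1}m(y,2s).\]
By the maximum principle and \eqref{doubling}, we have $|\widetilde w|\leq e^{CD}m(x,r)$ and
\[|w-\widetilde w|\leq C_Kr^{2K+1}e^{CD}m(x,r)\leq r^Km(x,r).\]
We take for $F_{x,r}$ the holomorphic extension of $z\mapsto\widetilde w((z-y)/s,0)$.
\end{proof}

Let $V_{x,r}=\log|F_{x,r}|$. The subharmonic function $V_{x,r}-\log m(x,r)$ is at most $CD$. By \eqref{cauchy}, it is at least $-CD$ at some point of $B(x,r)$. The mean value inequality around this point gives
\begin{equation}\label{L1}
\int_{\Bc(0,20)}\big|V_{x,r}(x+r\zeta)-\log m(x,r)\big|\dd\zeta\leq CD.
\end{equation}

Fix a smooth radial probability density $\psi$ on $\Cx^d$, supported in $\{1\leq|\zeta|\leq2\}$. We write $\psi_s=s^{-2d}\psi(\cdot/s)$, and define
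\[n(x,r)=\int V_{x,r}(x+r\zeta)\,(\psi_2-\psi_1)(\zeta)\dd\zeta.\]
This quantity measures the complex zeros near $x$. Indeed, by Jensen's formula in $\R^{2d}$, the spherical mean of a subharmonic function $V$ at radius $t$ has derivative $c_dt^{1-2d}\Delta V(\Bc(x,t))$. With \eqref{L1}, this gives
\begin{equation}\label{mass}
c\,r^{2-2d}\,\Delta V_{x,r}\big(\Bc(x,r)\big)\leq n(x,r)\leq CD.
\end{equation}
Let $\chi\geq0$ be smooth, equal to $1$ on $B(0,3/2)$ and supported in $B(0,2)$. We set
\[\NN(r)=\frac1r\int_{\R^d}\chi(x)\,n(x,r)\dd x.\]

\begin{lemma}\label{lem.zeros}
We have $\HH^{d-1}(\{f=0\}\cap B(0,1))\leq C\liminf_{r\to0}\NN(r)$.
\end{lemma}

\begin{proof}
Let $f(y)=0$ with $|y|<1$, and let $|x-y|\leq r/2$. Suppose that $F_{x,r}$ has no zero in $\Bc(y,r/4)$. Then $H=CD+\log m(x,r)-V_{x,r}$ is harmonic and non-negative there. By \eqref{cauchy} and \eqref{doubling}, it is at most $CD$ at some point of $B(y,r/8)$, so $H(y)\leq CD$ by Harnack's inequality. But Lemma \ref{lem.approx} gives $H(y)\geq K\log(1/r)\geq C_1D$, which is a contradiction for $C_1$ large.

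So $F_{x,r}$ vanishes at some $z\in\Bc(x,3r/4)$. Lelong's inequality gives $\Delta V_{x,r}(\Bc(z,r/4))\geq cr^{2d-2}$, and $n(x,r)\geq c$ by \eqref{mass}. The $r/2$-neighborhood of $\{f=0\}\cap B(0,1)$ thus has volume at most $Cr\NN(r)$. Hence this set is covered by $C\NN(r)r^{1-d}$ balls of radius $r$.
\end{proof}

\subsection{Two lemmas on plurisubharmonic functions}

The first lemma compares the logarithms of two close holomorphic functions. What matters is that the main error is proportional to the mass of the zeros.

\begin{lemma}\label{lem.stab}
Write $B_s=\Bc(0,s)$. Let $F$ be holomorphic near $\overline{B_8}$, with $|F|\leq1$ and $\sup_{B_1}|F|\geq e^{-D}$, where $D\geq1$. Let $G$ be holomorphic on $B_4$, with $|F-G|\leq\delta^2$ there. If $\delta\leq e^{-C_dD}$ for a large dimensional constant $C_d$, then
\[\int_{B_1}\big|\log|F|-\log|G|\big|\leq C\delta+C\delta^{c/D}\sigma,\qquad\text{where }\sigma=(\Delta\log|F|)(B_8).\]
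\end{lemma}

\begin{proof}
Let $V=\log|F|$, $V'=\log|G|$ and $p=2d/(2d-1)$. The Riesz decomposition on $B_8$ reads $V=H-P$, where $H\leq0$ is harmonic and $P\geq0$ is the Green potential of $\Delta V$. Since $|\zeta|^{2-2d}$ is locally in $L^p$, we have $\|P\|_{L^p(B_8)}\leq C\sigma$. Since $\sup_{B_1}H\geq-D$, Harnack's inequality gives $H\geq-CD$ on $B_4$. So $e^H\geq\delta$ there.

A plurisubharmonic function $\phi<1$ on the unit ball with $\phi(0)=0$ satisfies $\int_{B_{1/2}}e^{-\phi}\leq C$ \cite[4.4.5]{Ho90}. We apply this to $(V-V(z_1))/(2D)$ on $\Bc(z_1,6)$, where $|z_1|\leq1$ and $V(z_1)\geq-D$. It shows that the set $E=\{|F|<\delta\}\cap B_1$ has volume
\[|E|\leq C\delta^{1/(2D)}\leq|B_1|/2.\]
On $B_1\setminus E$ we have $|V-V'|\leq2\delta$, and there is a point $z_0\in B_1\setminus E$ with $P(z_0)\leq C\sigma$.

On $B_4$ we have $|G|\leq e^H+\delta^2\leq e^H(1+\delta)$. So $S=H+\delta-V'$ is non-negative and superharmonic on $B_4$, and $S(z_0)\leq C\sigma+3\delta$. The weak Harnack inequality gives $\|S\|_{L^p(B_1)}\leq C(\sigma+\delta)$. As $V-V'=S-P-\delta$, H\"older's inequality yields
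\[\int_E|V-V'|\leq C(\sigma+\delta)|E|^{1/(2d)}.\]
Adding the contribution of $B_1\setminus E$ ends the proof.
\end{proof}

The second lemma is a local version of the convexity of Ronkin's function, that is, of the mean of a periodic plurisubharmonic function over the real directions. We write $\zeta=v+iw$ with $v,w\in\R^d$.

\begin{lemma}\label{lem.convex}
There are functions $\omega_{jk}\in\CC_c^\infty(\Bc(0,9))$, $1\leq j,k\leq d$, such that every plurisubharmonic function $V\not\equiv-\infty$ on $\Bc(0,9)$ satisfies
\[\int V\,(\psi_4-3\psi_2+2\psi_1)\geq\sum_{j,k}\int V\,\partial_{v_j}\partial_{v_k}\omega_{jk}.\]
\end{lemma}

\begin{proof}
By mollification we may assume that $V$ is smooth. Let $V^s(\zeta)=V(s\zeta)$ and $M(s)=\int V^s\psi=\int V\psi_s$. The left-hand side equals $\int_1^4\ell(s)M''(s)\dd s$, where $\ell(s)=\min(2s-2,4-s)\geq0$. Moreover
\[s^2M''(s)=\sum_{j,k}\int\psi\,\big(v_jv_k\partial_{v_j}\partial_{v_k}+2v_jw_k\partial_{v_j}\partial_{w_k}+w_jw_k\partial_{w_j}\partial_{w_k}\big)V^s.\]
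The Levi form of $V^s$ is non-negative on the real vector $w$, which means that
\[\sum_{j,k}w_jw_k\partial_{w_j}\partial_{w_k}V^s\geq-\sum_{j,k}w_jw_k\partial_{v_j}\partial_{v_k}V^s.\]
For the mixed terms, write $v_j\psi=-\partial_{v_j}\widetilde\psi$, where $\widetilde\psi(\zeta)=\int_{|\zeta|}^\infty t\psi(t)\dd t$ is smooth and supported in $\{|\zeta|\leq2\}$. Two integrations by parts give
\[\int\psi\,v_jw_k\,\partial_{v_j}\partial_{w_k}V^s=-\int\partial_{w_k}(w_k\widetilde\psi)\,\partial_{v_j}^2V^s.\]
Thus $s^2M''(s)\geq\sum\int\alpha_{jk}\,\partial_{v_j}\partial_{v_k}V^s$, for smooth functions $\alpha_{jk}$ supported in $\{|\zeta|\leq2\}$ and independent of $V$ and $s$. The lemma follows with $\omega_{jk}=\int_1^4\ell(s)s^{-2d}\alpha_{jk}(\cdot/s)\dd s$.
\end{proof}

\subsection{Induction on scales}

\begin{lemma}\label{lem.rec}
If $K$ is large enough and $128r\leq r_0$, then
\[\NN(r)\leq\NN(2r)+Cr^{cK/D}\NN(128r)+CDr\log(1/r).\]
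\end{lemma}

\begin{proof}
Let $|x|\leq2$ and $F=F_{x,128r}$. Let $G$ be either $F_{x,2r}$, or $F_{y,r}$ with $|y-x|\leq9r$. Both functions are holomorphic on $\Bc(x,144r)$, and bounded there by $\mathfrak m=e^{CD}m(x,r)$. At the real points of this ball, both are within $(128r)^K\mathfrak m\leq r^{K/2}\mathfrak m$ of $f$.

Given $z=v+iw\in\Bc(x,36r)$ with $w\neq0$, consider the function $t\mapsto(F-G)(v+tw/|w|)$ on the disc $|t|<108r$. It is bounded by $2\mathfrak m$, and by $2r^{K/2}\mathfrak m$ on the real diameter. The two-constants theorem in the upper half-disc, at the point $t=i|w|$, gives
\[|F-G|\leq r^{cK}\mathfrak m\qquad\text{on }\Bc(x,36r).\]
By \eqref{cauchy}, we also have $\sup_{\Bc(x,9r)}|F|\geq e^{-CD}\mathfrak m$. We can therefore apply Lemma \ref{lem.stab} to $F/\mathfrak m$ and $G/\mathfrak m$, with unit of length $9r$ and with $CD$ in place of $D$. By \eqref{mass}, the mass $\sigma$ is at most $Cn(x,128r)$. We obtain
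\begin{equation}\label{glue}
\int_{\Bc(0,9)}\big|V_{x,128r}-\log|G|\big|(x+r\zeta)\dd\zeta\leq C\,e(x),\qquad e(x):=r^{cK}+r^{cK/D}n(x,128r).
\end{equation}

We now patch the approximations at scale $r$ into a single function, $W(z)=V_{\operatorname{Re}z,\,r}(z)$. The real parts of the points of $\Bc(x,9r)$ meet a bounded number of cells of the grid. So \eqref{glue} also holds with $W$ in place of $\log|G|$. For the same reason, \eqref{L1} and \eqref{doubling} give
\begin{equation}\label{Wbound}
\int_{\Bc(0,9)}|W(x+r\zeta)|\dd\zeta\leq CD\log(1/r).
\end{equation}
Using \eqref{glue}, then Lemma \ref{lem.convex}, then \eqref{glue} for $W$, we get
\begin{align*}
n(x,2r)-2n(x,r)&\geq\int V_{x,128r}(x+r\zeta)\,(\psi_4-3\psi_2+2\psi_1)(\zeta)\dd\zeta-Ce(x)\\
&\geq\sum_{j,k}\int W(x+r\zeta)\,\partial_{v_j}\partial_{v_k}\omega_{jk}(\zeta)\dd\zeta-Ce(x).
\end{align*}
We integrate against $\chi(x)\dd x$. Since $W$ does not depend on $x$, the derivatives in $v$ can be moved onto $\chi$:
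\[\iint\chi(x)W(x+r\zeta)\,\partial_{v_j}\partial_{v_k}\omega_{jk}(\zeta)\dd\zeta\dd x=r^2\iint\partial_j\partial_k\chi(x)\,W(x+r\zeta)\,\omega_{jk}(\zeta)\dd\zeta\dd x.\]
By \eqref{Wbound}, this is $O(Dr^2\log(1/r))$. Therefore
\[2r\big(\NN(2r)-\NN(r)\big)\geq-CDr^2\log(1/r)-Cr^{cK}-Cr^{1+cK/D}\NN(128r),\]
which is the claim as soon as $cK\geq2$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm.det}]
Let $M_j=\max_{0\leq i\leq j}\NN(2^{-i}r_0)$. By \eqref{mass}, $M_6\leq CD/r_0$. For $j\geq7$, Lemma \ref{lem.rec} gives
\[M_j\leq\big(1+C2^{-jcK/D}\big)M_{j-1}+CD2^{-j/2}.\]
Since $\sum_j2^{-jcK/D}\leq1+CD/K$, we conclude that
\[\sup_jM_j\leq\frac{CD}{r_0}\,e^{CD/K}\leq C_KD\,e^{(C+C_1)D/K}.\]
The constants $C$ and $C_1$ do not depend on $K$. We choose $K\geq2(C+C_1)/\eps$, and \eqref{local} follows from Lemma \ref{lem.zeros}.
\end{proof}

\begin{remark}\label{rem.analytic}
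If the metric is analytic, we can take for every $F_{x,r}$ the holomorphic extension of $f$ itself, and for $r_0$ a constant. The error $e(x)$ then disappears, and the same proof gives $\sup_jM_j\leq CD$. This recovers the classical linear bounds.
\end{remark}

\end{document}
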